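\documentclass{amsart}
\usepackage{amsthm,amsfonts,amssymb,amsmath}
\numberwithin{equation}{section}
\newcommand{\uu}{\underline}
\newcommand{\m}{\mathcal}
\newcommand{\eps}{\varepsilon}
\newcommand{\vac}{e_\emptyset}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title[Iterated Liftings and Dense Operator Algebras]
{Iterated Liftings and Strongly Dense Algebras which are not Ultraweakly Dense}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every finite $d\ge 2$ we construct a pure row contraction of length $d$
whose functional calculus is completely isometric and which has no non-trivial
invariant linear manifold. The ultraweakly closed algebra that it generates is
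a copy of the noncommutative analytic Toeplitz algebra, and yet it is strongly
dense in the algebra of all operators. Hence a strongly dense algebra need not
be ultraweakly dense, even if it is algebraically irreducible. It also follows
that the theorems of Brown--Chevreau--Pearcy and of Bercovici and Chevreau fail
for row contractions. The construction iterates minimal contractive liftings
whose symbols come from one explicit family of functional models.
\end{abstract}

\maketitle

\section{Introduction}

Extensions of Burnside's theorem to Hilbert space were first studied
systematically by Arveson \cite{Ar67}, see also \cite{RR73}. A unital algebra
$\m B\subset B(\m H)$ is \emph{$n$-transitive} if
$\{(bx_1,\dots,bx_n):b\in\m B\}$ is dense in $\m H^n$ whenever
$x_1,\dots,x_n$ are linearly independent. It is strongly dense in $B(\m H)$
exactly when it is $n$-transitive for all $n$. Arveson proved that a transitive
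algebra containing a maximal abelian self-adjoint algebra is strongly dense,
and later that it is even ultraweakly dense \cite{Ar74}. By results of Rickart
\cite{Ri50} and Yood \cite{Yo49}, a norm closed algebra without non-trivial
invariant linear manifolds is strongly dense. Here we use functional models and
liftings to show that in this second theorem the topology cannot be improved.

We are concerned with two questions.

(1) \emph{Is every strongly dense subalgebra of $B(\m H)$ ultraweakly dense?}
This is the ultraweak companion of the transitive algebra problem. For
self-adjoint algebras the answer is yes, by von Neumann's theorem. The two
closures of a non-self-adjoint algebra can differ \cite{LM78,Wo87}, but to our
knowledge it was open whether this can happen when the strong closure is
$B(\m H)$. The recent counterexamples to the invariant subspace problem
\cite{Cl26,Ba26} do not decide this. The algebra generated by one operator is
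commutative, so it is not even $2$-transitive. We do not use these examples.

(2) \emph{Does a row contraction with an isometric functional calculus have a
non-trivial invariant subspace?} For a single contraction the answer is yes, by
Brown, Chevreau and Pearcy \cite{BCP88}. Bercovici \cite{Be88} and Chevreau
\cite{Ch88} showed further that every weak$^*$ continuous functional on
$H^\infty$ is then of the form $u\mapsto\langle u(T)x,y\rangle$. For absolutely
continuous row \emph{isometries} the answer is also yes, by Kennedy
\cite{Ke11,Ke13}. We know no printed source for (2), which asks for the common
extension of these results.

Both answers are negative, and one example serves for both. The tool comes from
Dey, Gohm and Haria \cite{DGH15}. They obtain the minimal contractive liftings
of a row contraction $\uu C$ by gluing the functional model of a symbol
$\Theta$ to the minimal isometric dilation of $\uu C$. The part which is added
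depends only on $\Theta$, and $\uu C$ enters only through its defect space. So
we can design models with prescribed properties once and then attach them to
whatever has been built before.

In Section 2 we design these models. They are finite dimensional and nearly
determine the norm of a multiplier. Nevertheless each single vector in them is
annihilated by the adjoint of an inner multiplier close to the identity. In
Section 3 we attach infinitely many of them, with a small perturbation after
each step, and prove the main result. Section 4 translates it into statements
about symbols and liftings. In Section 5 we show on examples why nothing similar
happens for $d=1$. The perturbation lemma is proved in an appendix.

Inductive constructions with rapidly decreasing errors have been common in this
subject since Read \cite{Re84}. Read also found two isometries with orthogonal
ranges which generate a strongly dense algebra \cite{Re05}, but that algebra is
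ultraweakly dense as well \cite{Da06}. For other recent work on models and
invariant subspaces of row contractions see \cite{HM26,MS26}. We do not decide
whether $2$-transitivity implies strong density.

We close this introduction by fixing notation. Except in Section 5 we assume
$2\le d<\infty$. The full Fock space $\Gamma$ over $\mathbb C^d$ has the
orthonormal basis $(e_\alpha)$, indexed by words in the letters $1,\dots,d$, and
$e_\alpha\otimes e_\beta=e_{\alpha\beta}$. Inner products are linear in the first
variable. Put $L_\alpha e_\beta=e_{\alpha\beta}$ and
$R_\alpha e_\beta=e_{\beta\alpha}$. Let $\m A_d$ be the norm closed and
$F^\infty$ the ultraweakly closed unital algebra generated by
$\uu L=(L_1,\dots,L_d)$. The following facts can be found in \cite{DP99}, see
also \cite{AP95,Po91}.
\begin{itemize}
\item[(F1)] $F^\infty$ is the commutant of $\{R_1,\dots,R_d\}$.
\item[(F2)] Each $a\in F^\infty$ is the strong limit of a sequence of
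polynomials in $\uu L$ of norm at most $\|a\|$.
\item[(F3)] $F^\infty$ has no zero divisors, and
$a\mapsto a(0):=\langle a\vac,\vac\rangle$ is multiplicative.
\end{itemize}
We write $Q_m$ for the projection onto $\mathrm{span}\{e_\alpha:|\alpha|\le m\}$.
For $a\in M_p(F^\infty)$, projections on $\Gamma$ are understood to act
entrywise.

A closed subspace $\m H\subset\Gamma$ is \emph{co-invariant} if it is invariant
for all $L_j^*$, and hence for all $a^*$ with $a\in F^\infty$. If $\m H\neq\{0\}$,
the compression $\uu T$ of $\uu L$ to $\m H$ is a pure row contraction, and
$I-\sum_jT_jT_j^*$ has rank one. Its minimal isometric dilation is $\uu L$. Its
functional calculus is the ultraweakly continuous homomorphism
\[
\Phi:F^\infty\to B(\m H),\qquad \Phi(a)=P_{\m H}a|_{\m H}.
\]

Finally we recall the map $\m E$ of \cite[Section 3]{DGH15} for an inner symbol
$\Theta:\m D\to\Gamma\otimes\m D_C$. Write the space of the minimal isometric
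dilation of $\uu C$ as $\m H_C\oplus(\Gamma\otimes\m D_C)$, and put
$\m H_A=(\Gamma\otimes\m D_C)\ominus\mathrm{range}\,M_\Theta$. Then
$\m E_C(M_\Theta)$ is the compression of the dilation to $\m H_C\oplus\m H_A$.
It is a minimal contractive lifting of $\uu C$ \cite[Proposition 3.10]{DGH15}.
By Popescu's Beurling theorem \cite{Po89}, every co-invariant
$\m G\subset\Gamma$ is the orthogonal complement of the range of an inner
multi-analytic operator $M_\theta$. For a unit vector $\delta\in\m D_C$ we may
therefore take $\Theta=\theta\oplus I$ with respect to
$\m D_C=\mathbb C\delta\oplus\delta^\perp$. This gives
$\m H_A=\m G\otimes\delta$, and we say that $\m G$ is \emph{attached to $\uu C$
along $\delta$}.

\section{Functional Models from Repeated Words}

Fix an integer $q\ge1$ and put $n=4q+2$. A \emph{block} is a word of length $n$
of the form
\[
1^{2q}\,2\,\beta\,\beta\,1,\qquad |\beta|=q,
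\]
where $1^{2q}$ consists of $2q$ letters $1$. Define $r,\rho\in(0,1)$ by
\[
\frac{r^2}{1-r^2}=d^{3q/2},\qquad \rho^2=1-r^2,
\]
and consider the unit vectors
\[
\xi=d^{-q/2}\sum_{\alpha\text{ a block}}e_\alpha,\qquad
k=\rho\sum_{i\ge0}r^i\xi^{\otimes i}.
\]
Summing a geometric series gives
\begin{equation}\label{eq:k}
\langle\zeta\otimes k,k\rangle=r^i\langle\zeta,\xi^{\otimes i}\rangle
\qquad\text{for }\zeta\in(\mathbb C^d)^{\otimes in}.
\end{equation}
For $0\le t<n$ let
\[
\m S_t=\mathrm{span}\{L_\gamma^*\xi:|\gamma|=n-t\},\qquad
\m G_t=\m S_t\otimes k,\qquad \m G=\bigoplus_{t=0}^{n-1}\m G_t .
\]
The sum is orthogonal because vectors in $\m G_t$ are supported on words of
length congruent to $t$ modulo $n$. We have $L_j^*\m G_t\subset\m G_{t-1}$ for
$t\ge1$. Also $\m G_0=\mathbb Ck$ and
$L_j^*k=r(L_j^*\xi)\otimes k\in\m G_{n-1}$. Thus $\m G$ is finite dimensional
and co-invariant.

The first copy of $\beta$ in a block determines the second. Hence
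$\m S_t=(\mathbb C^d)^{\otimes(t-1)}\otimes e_1$ for $1\le t\le q+1$. It follows
that the vectors
\[
z_\beta=e_{\beta1}\otimes k,\qquad |\beta|\le q,
\]
are orthonormal and belong to $\m G$. For $0\le s\le q$ define a state on
$B(\Gamma)$ by
\[
\omega_s(X)=d^{-s}\sum_{|\beta|=s}\langle Xz_\beta,z_\beta\rangle .
\]
The next lemma says that the moments of a single vector functional are large,
while those of the average $\omega_s$ are small when $s$ is close to $q$.

\begin{lemma}\label{moments}
\begin{itemize}
\item[(a)] If $x,y\in\m G_t$ then
\[
\sum_{\alpha:\ n\text{ divides }|\alpha|}|\langle L_\alpha x,y\rangle|^2
\ge d^{q/2}\|x\|^2\|y\|^2 .
\]
\item[(b)] $\sum_{\alpha\ne\emptyset}|\omega_s(L_\alpha)|^2\le d^{3q/2-2s}$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) The operator
$D_t=\sum_{|\gamma|=n-t}\langle\,\cdot\,,L_\gamma^*\xi\rangle L_\gamma^*\xi$ has
range $\m S_t$. It is the partial trace, over the first $n-t$ tensor factors, of
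the projection onto $\xi$. Up to the order of the factors, $\xi$ is a tensor
product of basis vectors and $q$ copies of $d^{-1/2}\sum_je_j\otimes e_j$. A copy
of which exactly one factor is traced out contributes $d^{-1}I$ to $D_t$.
Everything else contributes a rank one projection or the scalar $1$. Hence
$D_t=d^{-c}P_{\m S_t}$ for some $c\le q$.

Write $x=u\otimes k$ and $y=v\otimes k$ with $u,v\in\m S_t$. Let
$\alpha=\alpha'\beta\gamma$, where the three parts have lengths $t$, $in$ and
$n-t$. By \eqref{eq:k},
\[
\langle L_\alpha x,y\rangle=\langle e_{\alpha'},v\rangle\,r^{i+1}\,
\langle e_\beta,\xi^{\otimes i}\rangle\,\langle e_\gamma\otimes u,\xi\rangle .
\]
Summing the squared moduli over $\alpha',\beta,\gamma$ and $i\ge0$ gives
\[
\|v\|^2\,\frac{r^2}{1-r^2}\,\langle D_tu,u\rangle\ge d^{q/2}\|u\|^2\|v\|^2 .
\]

(b) Let $\alpha\neq\emptyset$ and $|\beta|=s$. Then
$\langle L_\alpha z_\beta,z_\beta\rangle$ vanishes unless $|\alpha|=in$ for some
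$i\ge1$ and $\alpha=\beta1\gamma$ for some $\gamma$. So at most one $\beta$
contributes to $\omega_s(L_\alpha)$, and in that case \eqref{eq:k} gives
\[
\omega_s(L_\alpha)=d^{-s}r^i\langle e_{\gamma\beta1},\xi^{\otimes i}\rangle .
\]
The map $\beta1\gamma\mapsto\gamma\beta1$ is injective. Hence the sum in (b) is
at most $d^{-2s}\sum_{i\ge1}r^{2i}=d^{3q/2-2s}$.
\end{proof}

We convert the two estimates into statements about multipliers. The first
conversion follows Beurling's idea of projecting the constant function onto an
invariant subspace.

\begin{lemma}\label{kill}
For every $y\in\m G$ there is an isometry $g\in F^\infty$ with $g^*y=0$ and
$g(0)\ge1-nd^{-q/2}$.
\end{lemma}

\begin{proof}
Suppose first that $y\in\m G_t$. Let $\m N$ be the closed span of the vectors
$R_\beta^*y$. Their linear span consists of the vectors
\[
\eta_x=\sum_\alpha\langle y,L_\alpha x\rangle e_\alpha ,
\]
where $x\in\Gamma$ is finitely supported. If $n$ divides $|\alpha|$ then
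$L_\alpha^*y\in\m G_t$, so in the corresponding coefficient we may replace $x$ by
$P_{\m G_t}x$. By Lemma \ref{moments}(a),
\[
\|\eta_x\|^2\ge d^{q/2}\|P_{\m G_t}x\|^2\|y\|^2\ge d^{q/2}|\langle y,x\rangle|^2
=d^{q/2}|\langle\eta_x,\vac\rangle|^2 .
\]
Therefore $w:=\vac-P_{\m N}\vac$ satisfies $\|w\|^2\ge1-d^{-q/2}>0$.

The space $\m N^\perp$ is invariant for the $R_j$. For $\alpha\ne\emptyset$ we
get $\langle R_\alpha w,w\rangle=\langle R_\alpha w,\vac\rangle=0$, so the
vectors $R_\alpha w$ are pairwise orthogonal. Thus
$ge_\alpha:=R_\alpha w/\|w\|$ defines an isometry which commutes with the $R_j$.
By (F1) it belongs to $F^\infty$. Its range lies in $\m N^\perp$, so $g^*y=0$,
and $g(0)=\|w\|\ge1-d^{-q/2}$.

Consider the unitary $Ue_\alpha=\exp(2\pi\sqrt{-1}\,|\alpha|/n)e_\alpha$. Each
$R_\beta^*y$ lies in an eigenspace of $U$. So $\m N$ reduces $U$, we have
$Uw=w$, and $g$ commutes with $U$. Consequently $g^*$ leaves each of
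$\m G_0,\dots,\m G_{n-1}$ invariant.

Now let $y=\sum_ty_t$ with $y_t\in\m G_t$. Choose $g_0,\dots,g_{n-1}$
successively, with $g_t$ constructed as above for the vector
$g_{t-1}^*\cdots g_0^*y_t\in\m G_t$. Then $g=g_0\cdots g_{n-1}$ satisfies
$g^*y=0$ and $g(0)\ge(1-d^{-q/2})^n\ge1-nd^{-q/2}$.
\end{proof}

\begin{lemma}\label{norming}
If $m\le q$ and $a\in M_p(F^\infty)$ then
\[
\|P_{\m G}aP_{\m G}\|\ge\|Q_maQ_m\|-p\,(\mathrm{rank}\,Q_m)\,d^{m-q/4}\|a\| .
\]
\end{lemma}

\begin{proof}
Put $s=q-m$, and define an isometry $J$ from $Q_m\Gamma$ into the direct sum of
$d^s$ copies of $\m G$ by
\[
Je_\alpha=d^{-s/2}\bigoplus_{|\beta|=s}z_{\alpha\beta}.
\]
For $b\in F^\infty$ let $\Psi(b)=J^*(b\oplus\dots\oplus b)J$. If
$|\alpha|,|\alpha'|\le m$ then
\[
\langle\Psi(L_\gamma)e_\alpha,e_{\alpha'}\rangle
=\omega_s(L_{\alpha'}^*L_{\gamma\alpha}).
\]
For $|\gamma\alpha|\le|\alpha'|$ this equals
$\langle L_\gamma e_\alpha,e_{\alpha'}\rangle$, by the orthonormality of the
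$z_\beta$. For $|\gamma\alpha|>|\alpha'|$ we have
$\langle L_\gamma e_\alpha,e_{\alpha'}\rangle=0$. The displayed number is then
$\omega_s(L_{\gamma'})$ if $\gamma\alpha=\alpha'\gamma'$, and it is $0$ if there
is no such $\gamma'$. Different $\gamma$ give different non-empty words
$\gamma'$. Hence Lemma \ref{moments}(b) and the Cauchy--Schwarz inequality give
\[
|\langle\Psi(b)e_\alpha,e_{\alpha'}\rangle-\langle be_\alpha,e_{\alpha'}\rangle|
\le d^{m-q/4}\|b\vac\|
\]
for polynomials $b$, and by (F2) for all $b\in F^\infty$. It follows that
\[
\|\Psi(b)-Q_mb|_{Q_m\Gamma}\|\le(\mathrm{rank}\,Q_m)\,d^{m-q/4}\|b\|.
\]
Apply this to the entries of $a$, and note that the matrix $(\Psi(a_{ij}))$ has
norm at most $\|P_{\m G}aP_{\m G}\|$.
\end{proof}

The fixed letters in a block are needed only for the next lemma.

\begin{lemma}\label{code}
For $y\in\m G$ the series $a_y=\sum_\alpha\langle y,e_\alpha\rangle L_\alpha L_2$
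converges in norm, and $\|a_y\|\le(1+\rho\sqrt n)\|y\|$. The operator $a_k$ is an
isometry, and $L_2k\perp\m G$.
\end{lemma}

\begin{proof}
In a concatenation of blocks the word $1^{2q}2$ occurs only at the beginnings of
the blocks. Indeed, any letter $2$ inside $\beta\beta$ has another $2$ among the
$2q$ letters preceding it.

Let $\m W$ be the set of final segments, of length at least $n$, of
concatenations of blocks. Suppose that $\alpha,\alpha'\in\m W$ and that $\alpha2$
is a proper initial segment of $\alpha'2$. Then $\alpha2$ is an initial segment
of $\alpha'$. The last $n$ letters of $\alpha$ form a block. By the first
paragraph, they form one of the blocks in the concatenation from which $\alpha'$
is taken. The next letter of $\alpha'$ is therefore $1$, a contradiction. So the
isometries $L_\alpha L_2$, $\alpha\in\m W$, have pairwise orthogonal ranges.

Write $y=\sum_tu_t\otimes k$ with $u_t\in\m S_t$. The part of $y$ supported on
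$\m W$ contributes at most $\|y\|$ to $\|a_y\|$. The remaining part is
$\rho\sum_tu_t$. Each $u_t$ is homogeneous, so this part contributes at most
$\rho\sum_t\|u_t\|\le\rho\sqrt n\,\|y\|$.

Every non-empty word in the support of $k$ lies in $\m W$ and begins with $1$.
Thus all the isometries occurring in $a_k$ have pairwise orthogonal ranges, and
$a_k$ is an isometry. Finally, $L_2k$ is supported on words of length congruent
to $1$ modulo $n$, and it is orthogonal to $\m G_1=\mathbb C\,e_1\otimes k$.
\end{proof}

Since $n=4q+2$ and $\rho\le d^{-3q/4}$, taking $q$ large in the last three lemmas
proves everything that we need about these models.

\begin{theorem}\label{model}
For every $m\ge0$ and $\eps>0$ there are a finite dimensional co-invariant
subspace $\m G\subset\Gamma$ and a unit vector $k\in\m G$ with the following
properties.
\begin{itemize}
\item[(a)] For every $y\in\m G$ there is an isometry $g\in F^\infty$ with
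$g^*y=0$ and $g(0)\ge1-\eps$.
\item[(b)] $\|P_{\m G}aP_{\m G}\|\ge\|Q_maQ_m\|-p\eps\|a\|$ for all $p$ and all
$a\in M_p(F^\infty)$.
\item[(c)] $\|a_y\|\le2\|y\|$ for all $y\in\m G$, the operator $a_k$ is an
isometry, and $L_2k\perp\m G$.
\end{itemize}
\end{theorem}

\section{From Functional Models to Iterated Liftings}

We begin with the main result and its two principal consequences. The rest of
the section is devoted to its proof.

\begin{theorem}\label{main}
Let $2\le d<\infty$. There is a co-invariant subspace $\m H\subset\Gamma$ such
that the functional calculus $\Phi$ of the compression $\uu T$ of $\uu L$ to
$\m H$ has the following properties.
\begin{itemize}
\item[(a)] $\Phi:F^\infty\to B(\m H)$ is completely isometric.
\item[(b)] $\Phi(\m A_d)x=\m H$ for every non-zero $x\in\m H$.
\end{itemize}
\end{theorem}

\begin{corollary}\label{density}
The ultraweakly closed unital algebra generated by $\uu T$ is $\Phi(F^\infty)$.
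It has no non-trivial invariant linear manifold and is strongly dense in
$B(\m H)$, but it contains no non-zero compact operator. In particular, a
strongly dense algebra need not be ultraweakly dense.
\end{corollary}

\begin{proof}
By the Krein--\v Smulian theorem, an ultraweakly continuous isometry has
ultraweakly closed range. With (F2) this proves the first sentence. Strong
density follows from (b) by the Rickart--Yood argument, which we recall.

Let $X$ be a linear map on $\m H$ which commutes with $\Phi(\m A_d)$, and fix
$x\neq0$. By the open mapping theorem there is a constant $c$ such that each
$z\in\m H$ equals $\Phi(a)x$ with $\|a\|\le c\|z\|$. Then
$\|Xz\|\le c\|Xx\|\|z\|$, so $X$ is bounded. For each scalar $\lambda$ the map
$X-\lambda$ is zero or bijective, by Schur's lemma. Taking $\lambda$ in the
spectrum shows that $X$ is a scalar. Jacobson's density theorem now gives
$n$-transitivity for every $n$.

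Suppose that $K\in\Phi(F^\infty)$ is compact and $Kx\ne0$. Choose $b\in\m A_d$
with $\Phi(b)Kx=x$. The Riesz projection of $\Phi(b)K$ at $1$ is a non-zero
idempotent of finite rank in $\Phi(F^\infty)$. Since $\m H$ is infinite
dimensional by (a), this contradicts (F3).
\end{proof}

\begin{corollary}\label{bcp}
For $2\le d<\infty$ there is a pure row contraction $\uu T$, with
$I-\sum_jT_jT_j^*$ of rank one, which has a completely isometric functional
calculus and no non-trivial invariant subspace. The functional $a\mapsto a(0)$ on
$F^\infty$ is not a finite sum of functionals
$a\mapsto\langle\Phi(a)x,y\rangle$.
\end{corollary}

\begin{proof}
Only the last sentence needs proof. Such a finite sum would give a strongly
continuous functional on $B(\m H)$ which is unital and multiplicative on a
strongly dense subalgebra. It would then be multiplicative on $B(\m H)$, which is
impossible.
\end{proof}

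To prove Theorem \ref{main}(b) we keep track of the seminorm
\[
\nu(z)=\sup\{|\langle a\vac,z\rangle|:a\in F^\infty,\ \|a\|\le1\}\le\|z\|
\]
on $\Gamma$. For a non-zero finite dimensional subspace $\m K$, let
$\kappa(\m K)$ be the minimum of $\nu$ on its unit sphere.

\begin{definition}\label{adm}
A pair $(\m K,f)$, consisting of a finite dimensional co-invariant subspace of
$\Gamma$ and a unit vector $f\in\m K$, is \emph{admissible} if
\begin{itemize}
\item[(i)] $L_2f\perp\m K$,
\item[(ii)] $\|f-b\vac\|<1/4$ for some $b\in F^\infty$ with $\|b\|\le1$,
\item[(iii)] $\kappa(\m K)>1/9$.
\end{itemize}
\end{definition}

For example, $(\mathbb C\vac,\vac)$ is admissible. Condition (i) provides a
vector along which a model can be attached, and this leads to the inductive
step.

\begin{proposition}\label{lift}
Let $(\m H_C,f)$ be admissible, $m\ge0$ and $\eps>0$. There is an admissible pair
$(\m H_E,f')$ with $\m H_E\supsetneq\m H_C$ whose projections $P_C$ and $P_E$
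satisfy the following.
\begin{itemize}
\item[(a)] For every $z\in\m H_E$ there is an isometry $g\in F^\infty$ with
\[
\|g^*z-P_Cz\|\le\eps\|z\|.
\]
\item[(b)] $\|P_EaP_E\|\ge\|Q_maQ_m\|-p\eps\|a\|$ for all $p$ and all
$a\in M_p(F^\infty)$.
\end{itemize}
\end{proposition}

\begin{proof}
Decreasing $\eps$, we may assume that
\begin{equation}\label{eq:eps}
\min\{\kappa(\m H_C),1/8\}-2\eps>1/9 .
\end{equation}
If $g\in F^\infty$ is a contraction with $g(0)\ge1-\eps'$, then for all $\alpha$
\[
\|(g-I)e_\alpha\|=\|g\vac-\vac\|\le\sqrt{2\eps'}.
\]
Since $\|g-I\|\le2$ and $P_C$ has finite rank, we can fix $\eps'\in(0,\eps]$ so
small that every such $g$ satisfies
\begin{equation}\label{eq:near}
\|P_C(g^*-I)\|\le\eps .
\end{equation}
Let $\m G$ and $k$ be given by Theorem \ref{model} for $m$ and $\eps'$.

The unit vector $\delta=L_2f$ lies in the invariant subspace $\m H_C^\perp$. It
is orthogonal to each $L_j\m H_C^\perp$, because $f\in\m H_C$. Hence
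$We_\alpha:=L_\alpha\delta$ defines an isometry $W:\Gamma\to\m H_C^\perp$. We
have $aW=Wa$ for $a\in F^\infty$, and $Wy=a_yf$ for $y\in\m G$. Put
\[
\m H_E=\m H_C\oplus W\m G,\qquad f'=Wk .
\]
The identity $L_j^*Wy=WL_j^*y+\langle y,\vac\rangle L_j^*L_2f$ shows that
$\m H_E$ is co-invariant. The compression of $\uu L$ to $\m H_E$ is the minimal
contractive lifting obtained by attaching $\m G$ along $\delta$. Since $W^*aW=a$,
statement (b) follows from Theorem \ref{model}(b).

Let $z=x+Wy$ be a unit vector with $x\in\m H_C$ and $y\in\m G$. Choose $g$ for
$y$ as in Theorem \ref{model}(a). Then $g^*z\in\m H_E$ and $W^*g^*z=g^*y=0$, so
$g^*z\in\m H_C$. Also $g^*x\in\m H_C$. Thus \eqref{eq:near} gives
\begin{equation}\label{eq:g}
\|g^*z-x\|\le\eps,\qquad\|g^*x-x\|\le\eps .
\end{equation}
This proves (a).

It remains to check that $(\m H_E,f')$ is admissible. The vector $L_2f'=WL_2k$ is
orthogonal to $\m H_C$ and to $W\m G$, which is (i). Let $b$ be as in (ii) for
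$f$. Since $a_k$ is an isometry,
\[
\|f'-a_kb\vac\|=\|f-b\vac\|<1/4,
\]
which is (ii) for $f'$.

For (iii), keep $z=x+Wy$ and $g$ as above. We have $\|a_yb\|\le2\|y\|$ and
\[
|\langle a_yb\vac,Wy\rangle|\ge\|y\|^2-\|a_y\|\,\|b\vac-f\|\,\|y\|
\ge\tfrac12\|y\|^2 .
\]
Hence $\nu(Wy)\ge\|y\|/4$. To combine this with the bound on $\m H_C$, put
\[
h_1=\tfrac12(I+g)g,\qquad h_2=\tfrac12(I-g).
\]
Then
\[
h_1h_1^*+h_2h_2^*\le\tfrac14(I+g)(I+g)^*+\tfrac14(I-g)(I-g)^*
=\tfrac12(I+gg^*)\le I .
\]
So $\lambda_1h_1a_1+\lambda_2h_2a_2$ is a contraction whenever
$a_1,a_2\in F^\infty$ are contractions and $|\lambda_1|^2+|\lambda_2|^2=1$. It
follows that
\[
\nu(z)^2\ge\nu(h_1^*z)^2+\nu(h_2^*z)^2 .
\]
By \eqref{eq:g}, $\|h_1^*z-x\|\le3\eps/2$ and
$\|h_2^*z-\frac12Wy\|\le\eps/2$. Therefore
\[
\nu(z)\ge\big(\nu(x)^2+\tfrac14\nu(Wy)^2\big)^{1/2}-2\eps
\ge\min\{\kappa(\m H_C),1/8\}-2\eps ,
\]
and (iii) follows from \eqref{eq:eps}.
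\end{proof}

A lifting always has a non-trivial invariant subspace. We destroy it by a
perturbation. Call a finite dimensional co-invariant subspace $\m K$
\emph{irreducible} if every operator on $\m K$ equals $a^*|_{\m K}$ for some
polynomial $a$ in $\uu L$.

\begin{lemma}\label{irr}
Let $(\m K,f)$ be admissible with $\dim\m K\ge2$, and let $\eps>0$. There is an
admissible pair $(\m K',f')$ such that $\m K'$ is irreducible and
$\|P_{\m K}-P_{\m K'}\|<\eps$.
\end{lemma}

\begin{proof}
Lemma \ref{perturb} in the appendix gives an irreducible $\m K'$ and a unit vector
$f'\in\m K'$ which satisfy (i), with $\|f-f'\|<\eps$ and
$\|P_{\m K}-P_{\m K'}\|<\eps$. Then $\kappa(\m K')\ge(1-\eps)\kappa(\m K)-\eps$.
Hence (ii) and (iii) also hold if $\eps$ is small enough.
\end{proof}

We now alternate the two steps. Start with $\m K_0=\mathbb C\vac$ and $f_0=\vac$.
Suppose that $(\m K_l,f_l)$ is admissible and that $\m K_l$ is irreducible. Choose
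$c_l\ge1$, with $c_l\ge c_{l-1}$ if $l\ge1$, such that
\begin{equation}\label{eq:c}
\text{every }X\in B(\m K_l)\text{ equals }a^*|_{\m K_l}
\text{ for some }a\in F^\infty\text{ with }\|a\|\le c_l\|X\| .
\end{equation}
Only then put $\eps_l=2^{-l-1}/c_l$. Proposition \ref{lift}, with $m=l$ and
$\eps=\eps_l$, gives a larger space $\tilde{\m K}_l$. Lemma \ref{irr}, applied to
this space with $\eps=\eps_l$, gives $(\m K_{l+1},f_{l+1})$. Let $P_l$ and
$\tilde P_l$ be the projections onto $\m K_l$ and $\tilde{\m K}_l$. Then
\begin{equation}\label{eq:P}
P_l\le\tilde P_l,\qquad\|P_{l+1}-\tilde P_l\|\le\eps_l,\qquad
\sigma_l:=\sum_{i\ge l}\eps_i\le\frac{2^{-l}}{c_l}.
\end{equation}

\begin{lemma}\label{limit}
The projections $P_l$ converge strongly to the projection $P$ onto a co-invariant
subspace $\m H$. Moreover $\|(I-P)\tilde P_l\|\le\sigma_l$, and
$\nu(z)\ge\|z\|/9$ for all $z\in\m H$.
\end{lemma}

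\begin{proof}
Write $P_{l+1}-P_l=(\tilde P_l-P_l)+(P_{l+1}-\tilde P_l)$. The second summands
form a norm convergent series. The first summands are positive and therefore have
bounded increasing partial sums. So $P_l$ converges strongly to a projection $P$.
The identities $(I-P_l)L_j^*P_l=0$ pass to the limit.

We have $\|(I-P_{l+1})\tilde P_l\|\le\eps_l$, and for $i>l$
\[
\|(I-P_{i+1})\tilde P_l\|\le\eps_i+\|(I-\tilde P_i)\tilde P_l\|
\le\eps_i+\|(I-P_i)\tilde P_l\| .
\]
This gives the norm estimate. Finally,
$\nu(z)=\lim_l\nu(P_lz)\ge\|z\|/9$ for $z\in\m H$.
\end{proof}

\begin{proposition}\label{transitive}
For every unit vector $y\in\m H$ the set $\{a^*y:a\in F^\infty\}$ is dense in
$\m H$.
\end{proposition}

\begin{proof}
For each $i$, Proposition \ref{lift}(a) applied to $\tilde P_iy$ gives an
isometry $g_i\in F^\infty$ with $\|g_i^*\tilde P_iy-P_iy\|\le\eps_i$. By
\eqref{eq:P},
\[
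\|g_i^*P_{i+1}y-P_iy\|\le2\eps_i .
\]
The $g_i^*$ are contractions, so for $i>l$ these estimates add up to
\[
\|g_l^*g_{l+1}^*\cdots g_{i-1}^*P_iy-P_ly\|\le2\sigma_l .
\]
Since $P_iy\to y$, for each $l$ there is $h\in F^\infty$ with
$\|h^*y-P_ly\|\le3\sigma_l$.

Let $z\in\m H$ be a unit vector, and let $l$ be so large that $\|P_ly\|\ge1/2$. By
\eqref{eq:c} there is $a\in F^\infty$ with $a^*P_ly=P_lz$ and $\|a\|\le2c_l$. Then
\[
\|(ha)^*y-P_lz\|\le6c_l\sigma_l\le6\cdot2^{-l}.
\]
Letting $l\to\infty$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
(a) Let $a\in M_p(F^\infty)$. By Lemma \ref{limit} and Proposition \ref{lift}(b),
\[
\|PaP\|\ge\|\tilde P_la\tilde P_l\|-2\sigma_l\|a\|
\ge\|Q_laQ_l\|-(p\eps_l+2\sigma_l)\|a\| .
\]
The right hand side tends to $\|a\|$.

(b) By Proposition \ref{transitive} and (F2), the operators $T_j^*$ have no common
non-trivial closed invariant subspace. Hence the $T_j$ have none. Put
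$\Omega=P\vac$. Given $x\ne0$, we can therefore choose a polynomial $b$ such that
$x'=\Phi(b)x$ satisfies $\|x'-\Omega\|\le1/18$.

For $z\in\m H$ we have $\langle\Phi(a)\Omega,z\rangle=\langle a\vac,z\rangle$.
Using (F2) and Lemma \ref{limit}, we obtain
\[
\sup\{|\langle\Phi(a)x',z\rangle|:a\in\m A_d,\ \|a\|\le1\}
\ge\nu(z)-\frac{\|z\|}{18}\ge\frac{\|z\|}{18}.
\]
Thus the bounded linear map $\m A_d\to\m H$, $a\mapsto\Phi(a)x'$, has an adjoint
which is bounded below. It is therefore surjective, and so
$\Phi(\m A_d)x=\m H$.
\end{proof}

\section{Prime Symbols and Maximal Invariant Subspaces}

In \cite[Section 3]{DGH15} intermediate liftings are related to factorizations of
symbols. From this point of view, Theorem \ref{main} provides a symbol with an
infinite dimensional model which does not factor. Let $M_\theta$ be an inner
multi-analytic operator with range $\m H^\perp$, where $\m H$ is the space of
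Theorem \ref{main}.

\begin{corollary}\label{prime}
\begin{itemize}
\item[(a)] $\m H^\perp$ is maximal among the proper closed $\uu L$-invariant
subspaces of $\Gamma$, and it has infinite codimension.
\item[(b)] If $M_\theta=M_1M_2$ with inner multi-analytic operators $M_1$ and
$M_2$, then $M_1$ or $M_2$ is unitary.
\item[(c)] Every row contraction $\uu C$ of length $d$ with non-zero defect has a
minimal contractive lifting $\uu E$ with lower right corner unitarily equivalent
to $\uu T$. No closed $\uu E^*$-invariant subspace lies strictly between $\m H_C$
and $\m H_E$.
\item[(d)] $F^\infty$ is a primitive Banach algebra.
\end{itemize}
\end{corollary}

\begin{proof}
If $\m M\supset\m H^\perp$ is closed and invariant, then $\m M\ominus\m H^\perp$
is invariant for $\uu T$. This proves (a). In (b) the range of $M_1$ is therefore
$\Gamma$ or $\m H^\perp$. In the first case $M_1$ is onto, and in the second case
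$M_2$ is onto. For (c), attach $\m H$ to $\uu C$ along any unit vector of
$\m D_C$. The subspaces in question correspond to the non-trivial invariant
subspaces of $\uu T^*$. Finally, $\Phi$ is a faithful algebraically irreducible
representation, which is (d).
\end{proof}

\section{Examples from Blaschke Products}

We now let $d=1$, so that $\Gamma=H^2$ and $F^\infty=H^\infty$. Each of the
properties (a) and (b) in Theorem \ref{model} occurs separately.

\begin{example}
Let $\theta(z)=(r-z)/(1-rz)$ with $0<r<1$, and $\m G=H^2\ominus\theta H^2$. The
choice $g=\theta$ gives property (a) with $\eps=1-r$. But compression to $\m G$ is
evaluation at $r$, so (b) fails for small $\eps$. For $\theta(z)=z^{m+1}$ the
situation is reversed. Property (b) holds with $\eps=0$, while $g^*z^m=0$ forces
$g(0)=0$.
\end{example}

The two properties cannot be combined when $d=1$.

\begin{example}
Let $\theta$ be any non-constant finite Blaschke product, and
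$\m G=H^2\ominus\theta H^2$. The backward shift on $\m G$ has a cyclic vector $y$.
Since $g^*$ commutes with the backward shift, $g^*y=0$ implies
$P_{\m G}gP_{\m G}=0$. Then (b) gives $|g(0)|\le\eps$, which contradicts (a) when
$\eps<1/2$.
\end{example}

The same argument shows that for $d\ge2$ and $\eps<1/2$ the isometry in Theorem
\ref{model}(a) must depend on $y$. It is this dependence which separates the
strong closure from the ultraweak closure in Corollary \ref{density}.

\section{Appendix}

The following lemma was used in the proof of Lemma \ref{irr}. It perturbs a
co-invariant subspace by perturbing its compression and then applying Popescu's
Poisson kernel \cite{Po99}.

\begin{lemma}\label{perturb}
Let $\m K\subset\Gamma$ be co-invariant with $2\le\dim\m K<\infty$, and let
$f\in\m K$ be a unit vector with $L_2f\perp\m K$. For every $\eps>0$ there are an
irreducible co-invariant subspace $\m K'$ and a unit vector $f'\in\m K'$ such that
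\[
L_2f'\perp\m K',\qquad\|f-f'\|<\eps,\qquad\|P_{\m K}-P_{\m K'}\|<\eps .
\]
\end{lemma}

\begin{proof}
Let $\uu C$ be the compression of $\uu L$ to $\m K$, so that $C_2f=0$. Choose an
orthonormal basis $u_1=f,u_2,\dots,u_N$ of $\m K$. Define $S_1u_i=u_{i+1}$ for
$i<N$ and $S_1u_N=0$, and put $S_2=S_1^*$ and $S_j=0$ for $j>2$. The tuple $\uu S$
generates $B(\m K)$ as an algebra, and $S_2f=0$. For $0\le s\le1$ put
\[
\uu C(s)=(1-s)\uu C+s\uu S .
\]
Then $C_2(s)f=0$. Choose $N^2$ words for which the $S_\alpha$ form a basis of
$B(\m K)$. The determinant of the corresponding operators $C_\alpha(s)$ with
respect to this basis is a polynomial in $s$ which does not vanish at $1$. Hence
$\uu C(s)$ generates $B(\m K)$ for all sufficiently small $s>0$.

Put $\Omega=P_{\m K}\vac$ and
\[
J_sy=\sum_\alpha\langle y,C_\alpha(s)\Omega\rangle e_\alpha\qquad(y\in\m K).
\]
Since $C_\alpha\Omega=P_{\m K}e_\alpha$, the map $J_0$ is the inclusion of $\m K$
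in $\Gamma$. Consider the positive maps $\phi_s(X)=\sum_jC_j(s)XC_j(s)^*$. The
tuple $\uu C$ is pure and $\m K$ is finite dimensional, so
$\|\phi_0^{\,l}(I)\|<1/2$ for some $l$. The same inequality holds for $\phi_s$
when $s$ is small. Hence $\|\phi_s^{\,i}(I)\|\le c\,2^{-i/l}$ for all $i$, with
$c$ independent of small $s$. The part of $J_s$ of degree $i$ has norm at most
$\|\phi_s^{\,i}(I)\|^{1/2}$. So the series defining $J_s$ converges uniformly in
$s$, and $\|J_s-J_0\|\to0$ as $s\to0$.

For small $s>0$ the map $J_s$ is injective and $L_j^*J_s=J_sC_j(s)^*$. Therefore
$\m K_s=J_s\m K$ is co-invariant and irreducible. Its projection
$J_s(J_s^*J_s)^{-1}J_s^*$ tends to $P_{\m K}$ in norm. The vector
$f_s=J_s(J_s^*J_s)^{-1}f\in\m K_s$ tends to $f$, and for $y\in\m K$
\[
\langle L_2f_s,J_sy\rangle=\langle f_s,J_sC_2(s)^*y\rangle
=\langle C_2(s)f,y\rangle=0 .
\]
Take $\m K'=\m K_s$ and $f'=f_s/\|f_s\|$ with $s$ small.
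\end{proof}

\end{document}
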